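\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Spatial mixing and approximate counting for the Potts model\\ closer to the uniqueness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $q$-state anti-ferromagnetic Potts model with activity $0\le\beta<1$ on graphs of maximum degree $\Delta$. Yin and Zhang proved strong spatial mixing and gave an FPTAS when $q>3(1-\beta)\Delta+1$. The conjectured threshold is $q=(1-\beta)\Delta$. We obtain both conclusions in two further regimes, with no assumption on the cycles of the graph.

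(1) They hold when $\beta\ge 3/4$ and $q\ge(1-\beta)\Delta/\beta^3$. This covers every $\beta\ge 1-q/\Delta+3q^2/\Delta^2$, while for even $q$ approximation is hard when $\beta<1-q/\Delta$. So the bound is asymptotically optimal as $\Delta/q\to\infty$.

(2) For large $\Delta$ they hold for every $\beta$ when $q\ge\frac{11}{7}(1-\beta)\Delta$. For proper colorings this lowers the best bound for deterministic approximate counting from $1.809\Delta$ to $1.572\Delta$.
\end{abstract}

\section{Introduction}

The anti-ferromagnetic \emph{Potts model} on a graph $G=(V,E)$ has $q\ge3$ colors and an \emph{activity} $0\le\beta<1$. A configuration $\sigma\in[q]^V$ with $k$ monochromatic edges has weight $\beta^k$, where $0^0=1$. The total weight is the \emph{partition function}, and the normalized weights form the \emph{Gibbs measure}. For $\beta=0$ the partition function counts proper $q$-colorings.

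On the infinite $\Delta$-regular tree the model has a phase transition at $q=(1-\beta)\Delta$; see~\cite{WXY26} for the sharp uniqueness statement. If $q\ge 4$ is even and $q<(1-\beta)\Delta$, there is no FPRAS on graphs of maximum degree $\Delta$ unless $\mathrm{NP}=\mathrm{RP}$~\cite{GSV15}. On the other side of the threshold one expects strong spatial mixing and an FPTAS on every graph of maximum degree $\Delta$, as Weitz~\cite{Wei06} proved for the hardcore model.

Building on the recursion of Gamarnik and Katz~\cite{GK12}, Yin and Zhang~\cite{YZ15} proved strong spatial mixing and gave an FPTAS for sparse graph families described by a contraction function. For maximum degree $\Delta$ their condition is $q>3(1-\beta)\Delta+1$. Dobrushin's condition reaches $q>2(1-\beta)\Delta$. Beyond it, the best results we know for general graphs come from couplings of the flip dynamics. Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ24} turned the coupling of Carlson and Vigoda~\cite{CV25} into an FPTAS for colorings with $q\ge1.809\Delta$ and $\Delta\ge125$. Shao and Shi~\cite{SS26} proved coupling independence for all $\beta$ when $q>11\Delta/6$, and report zero-freeness for $q\ge1.809\Delta$ in companion work. Smaller constants are known when short cycles are excluded. Strong spatial mixing holds for colorings of triangle-free graphs above $1.764\Delta$~\cite{GMP05,GKM15}, and on trees close to the threshold~\cite{CLMM23,BBR23}.

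Randomized algorithms have recently gone further. Chen and Liu~\cite{CL26} proved an optimal spectral gap for the Glauber dynamics when $q\ge(1+\eps)(1-\beta)\Delta$, for large $\Delta$ and girth at least five. For colorings of general graphs, Li and Oveis Gharan~\cite{LO26} did so for $q\ge1.7408\Delta$, and Yang~\cite{Yan26} for $q\ge(1+1/e+\eps)\Delta$. On graphs of exponential growth, a spectral gap does not imply strong spatial mixing in general, and it is not known to give an FPTAS.

\subsection{Contributions}

Our first result is the decay of correlation.

\begin{theorem}[Main theorem: strong spatial mixing]\label{thm:ssm}
There is an absolute constant $\Delta_0$ with the following property. Let $q\ge3$, $\Delta\ge3$ and $0\le\beta<1$ satisfy one of the conditions
\begin{enumerate}
\item[(i)] $\beta\ge3/4$ and $q\ge(1-\beta)\Delta/\beta^3$;
\item[(ii)] $\Delta\ge\Delta_0$ and $q\ge\frac{11}{7}(1-\beta)\Delta$.
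\end{enumerate}
Then the $q$-state Potts model with activity $\beta$ has strong spatial mixing on the graphs of maximum degree at most $\Delta$.
\end{theorem}

\begin{remark*}
The definition in~\cite{YZ15} allows a factor polynomial in $|V|$ in front of the exponential decay. Ours (Definition~\ref{def:ssm}) does not. For colorings, condition (ii) also improves the bound $1.764\Delta$ cited above for triangle-free graphs.
\end{remark*}

The same estimate gives a deterministic algorithm.

\begin{theorem}[Main theorem: approximate counting]\label{thm:fptas}
Fix $q$, $\Delta$ and $\beta$ satisfying (i) or (ii). There is an FPTAS for the partition function on graphs of maximum degree at most $\Delta$.
\end{theorem}

\begin{remark*}
Put $t=q/\Delta$. If $1-\beta\le t(1-3t)$, then $1-\beta\le\frac1{12}$ and $\beta^3\ge1-3t$, so (i) holds. Thus for even $q\ge4$ the problem has an FPTAS when
\[
\beta\ge1-\frac q\Delta+\frac{3q^2}{\Delta^2},
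\qquad\text{and is hard to approximate when}\qquad
\beta<1-\frac q\Delta .
\]
For fixed $q$, this locates the computational threshold for $1-\beta$ up to a factor $1+O(1/\Delta)$.
\end{remark*}

We do not prove the full conjecture. For fixed $\beta$ and $\Delta\to\infty$ a constant factor remains, namely $\frac{11}7$, or $\beta^{-3}$ if that is smaller. For randomized counting of colorings, Yang's constant $1+1/e$ is smaller than ours. Our $\Delta_0$ is very large. Finally, we treat a bound on the maximum degree, and not the families of bounded average degree in~\cite{YZ15}; see~\cite{LY26} for recent progress on those.

\subsection{Techniques}

We measure the influence of a vertex in an $\ell_2$ norm over colors, as was done on trees in~\cite{CLMM23,BBR23}. On a graph with cycles, the recursion of~\cite{GK12} uses a different sub-instance for each color, and this breaks the $\ell_2$ argument. We give two recursions that avoid the problem.

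The first, used for (i), is an inequality at a single vertex for the generator of the Glauber dynamics. It is a local form of the Bochner method~\cite{BCDP06}, which was organized vertex by vertex in~\cite{CL26}. Our new step is to write the interaction along an edge as an expectation over the event that the edge is monochromatic. Completing a square on that event gives the asymptotically sharp constant, whatever the cycles of the graph. A maximum principle then gives decay with distance.

The second, used for (ii), deletes a vertex and reveals its neighbors one at a time. It needs a sharp bound on the variance of a weighted count of available colors. We get this from an inequality saying that variance is almost subadditive over color classes. Its proof uses the single-color projections of Li and Oveis Gharan~\cite{LO26} and a comparison like the one of Yang~\cite{Yan26}. The Poincar\'e inequality that it requires is supplied by the induction itself, through the partition argument of Chen and Feng~\cite{CF24}.

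With worst-case estimates this recursion stops at $1.7408$, the constant of~\cite{LO26}. To reach $\frac{11}{7}$ we trade off two effects of triangles. A neighborhood with few edges leaves many colors available. In a neighborhood with many edges, revealing some neighbors lowers the degrees of the others.

\section{Preliminaries}

We write $\theta=1-\beta$, and $d_v$ for the degree of $v$. The degree bound $\Delta$ may be any real number at least $1$.

\paragraph{Spatial mixing.}
A \emph{pinning} is a configuration $\tau\in[q]^\Lambda$ on a set $\Lambda\subseteq V$. It defines a distribution $\mu^\tau$ on $[q]^{V\setminus\Lambda}$, with a factor $\beta$ for each monochromatic edge not contained in $\Lambda$. If $\tau$ is feasible, this is the conditional Gibbs measure. Let $\mu^\tau_v$ be its marginal at $v$.

\begin{definition}\label{def:ssm}
The model has \emph{strong spatial mixing} on a family of graphs if there are $C>0$ and $\gamma<1$ such that
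$\|\mu_v^\tau-\mu_v^{\tau'}\|_{\mathrm{TV}}\le C\gamma^{\dist(v,S)}$
for every graph in the family, all pinnings $\tau,\tau'$ on a common set $\Lambda$, and every $v\notin\Lambda$. Here $S$ is the set where $\tau$ and $\tau'$ differ.
\end{definition}

\paragraph{Instances.}
An \emph{instance} is a graph of maximum degree at most $\Delta$ with a \emph{field} $h_v:[q]\to[0,1]$ at each vertex. We require $h_v$ to be a convex combination of functions $c\mapsto\beta^{k(c)}$, where the $k(c)$ are nonnegative integers with sum at most $\Delta-d_v$. The Gibbs measure $\mu$ of the instance has the extra factor $\prod_vh_v(\sigma_v)$. Deleting a vertex or an edge gives an instance. So does pinning a vertex, which we do by deleting it and updating the fields of its neighbors.

Let $n_v(c)$ be the number of neighbors of $v$ with color $c$. Given the colors $\sigma_{-v}$ of the other vertices, $v$ has color $c$ with probability $h_v(c)\beta^{n_v(c)}/a_v$, where $a_v=\sum_ch_v(c)\beta^{n_v(c)}$. The inequality $\beta^k\ge1-\theta k$ and Jensen's inequality give
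\begin{equation}\label{eq:a}
\sum_ch_v(c)\ge q-\theta(\Delta-d_v),\qquad a_v\ge q-\theta\Delta,\qquad a_v\ge q\beta^{\Delta/q}.
\end{equation}
Throughout, $a$ denotes one of the two lower bounds on $a_v$, and $\rho=\theta/a$. We always have $a>1$, and $q\ge\Delta+2$ if $\beta=0$. Every conditional probability of a color at a vertex is at most $1/a$.

\paragraph{Influence.}
Functions are defined on the support of $\mu$. Norms and inner products are those of $L^2(\mu)$, and $\sd$ is the standard deviation. Put
\[
P_vf=\E[f\mid\sigma_{-v}],\qquad D_v=I-P_v,\qquad \LL=\sum_vD_v,\qquad \EE(f)=\ip f{\LL f}=\sum_v\|D_vf\|^2 .
\]
The $D_v$ are orthogonal projections. If $u$ and $v$ are not adjacent, then $D_u$ and $D_v$ commute, so $\ip{D_uf}{D_vf}=\|D_uD_vf\|^2\ge0$. The Glauber dynamics is irreducible, so the kernel of $\LL$ consists of the constants. Hence the Poincar\'e inequality $\Var f\le K\EE(f)$ for all $f$ is equivalent to $\EE(f)\le K\|\LL f\|^2$ for all $f$.

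For a function $F$, define its \emph{influence} at $v$ and its \emph{local variation} at $w$ by
\[
I_v(F)=\sd\big(\E[F\mid\sigma_v]\big),\qquad \ell_w(F)=\max_\sigma\ \sd(F\mid\sigma_{-w}).
\]
Thus $I_v(F)$ is the maximum of $\ip Fy$ over functions $y$ of $\sigma_v$ with $\E y=0$ and $\|y\|=1$. Each $\ell_w$ is a seminorm, and $\|D_wF\|\le\ell_w(F)$.

\paragraph{A single edge.}
Let $uv$ be an edge, and condition on the colors of all other vertices. The probability of $(\sigma_u,\sigma_v)=(b,c)$ is then proportional to
\[
\pi_u(b)\,\pi_v(c)\,(1-\theta\one[b=c]),
\]
where $\pi_u,\pi_v\le1/a$ are the conditional laws with the edge deleted. The marginal of $\sigma_u$ is at least $(1-\rho)\pi_u$, and likewise for $v$.

\begin{lemma}\label{lem:edge}
The following hold in this conditional measure.
\begin{enumerate}
\item[(a)] $\sd(P_v\alpha)\le\rho\,\sd(\alpha)$ for every function $\alpha$ of $\sigma_v$.
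\item[(b)] $\sd(P_vf)\le(\|D_uf\|+\rho\|D_vf\|)/(1-\rho^2)$ for every $f$.
\item[(c)] Write $f=f_u+f_v+r$, where $f_u$ depends only on $\sigma_u$, $f_v$ only on $\sigma_v$, and $r$ is orthogonal to all such functions. Then $\|D_vf\|^2\ge\|r\|^2+(1-\rho^2)\Var f_v$, and
\[
\ip{D_uf}{D_vf}\ge\|r\|^2-\frac{\rho}{\sqrt{1-\rho^2}}\|D_uf\|\,\|D_vf\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $b\neq b'$ with $\pi_v(b)\ge\pi_v(b')$. The law of $\sigma_v$ given $\sigma_u=b$ dominates its law given $\sigma_u=b'$ at every color except $b$. So the two laws have total variation distance at most $\theta\Pr[\sigma_v=b\mid\sigma_u=b']\le\rho$. The same holds with $u$ and $v$ exchanged. Hence $P_uP_v$ shrinks the oscillation of a function of $\sigma_v$ by a factor $\rho^2$, and its nontrivial eigenvalues on such functions are at most $\rho^2$. For centered $\alpha$ this gives $\|P_v\alpha\|^2=\ip\alpha{P_uP_v\alpha}\le\rho^2\|\alpha\|^2$.

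(b) From $P_vf=P_vD_uf+P_vP_uf$ and (a) we get $\sd(P_vf)\le\|D_uf\|+\rho\,\sd(P_uf)$. Combine this with the symmetric inequality.

(c) We have $P_ur=P_vr=0$, so $D_vf=D_vf_v+r$ is an orthogonal sum. By (a), $\|D_vf_v\|^2\ge(1-\rho^2)\Var f_v$. Finally, $\ip{D_uf}{D_vf}=\|r\|^2-\ip{D_uf_u}{P_vf_v}$, and the last inner product is at most $\|D_uf\|\,\rho\,\sd(f_v)$.
\end{proof}

\section{Recursion}

In this section we prove two recursions, and two estimates for the coefficients of the second. The first recursion is useful when $\beta$ is close to $1$.

\begin{lemma}\label{lem:bochner}
Let $\beta>0$, $\lambda=\ln(1/\beta)$ and
$\kappa=\dfrac{\theta^2\Delta}{e\lambda\beta^{5/2}a(1-\rho)^2}$.
For every function $f$ and vertex $v$,
\[
2\ip{D_vf}{\LL f}\ge\|D_vf\|^2-\frac\kappa\Delta\sum_{u\sim v}\left(\frac{\|D_uf\|+\rho\|D_vf\|}{1+\rho}\right)^2 .
\]
\end{lemma}

\begin{proof}
Put $g=D_vf$, $\bar f=P_vf$ and $n=n_v(\sigma_v)$. Vertices not adjacent to $v$ contribute nonnegative terms, so
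\begin{equation}\label{eq:expand}
\ip g{\LL f}\ge\|g\|^2+\sum_{u\sim v}\Big(\|D_ug\|^2+\ip g{D_u\bar f}\Big).
\end{equation}
Fix $u\sim v$. Given the colors outside $\{u,v\}$, the function $\bar f$ depends only on $\sigma_u$. Let $\pi_u(\bar f)$ be its mean under $\pi_u$, and put $\psi=\bar f-\pi_u(\bar f)$ and $\chi_u=\one[\sigma_u=\sigma_v]$. When $\sigma_v=c$,
\[
P_u\bar f=\pi_u(\bar f)-\frac{\theta\pi_u(c)\psi(c)}{1-\theta\pi_u(c)}=\pi_u(\bar f)-\frac\theta\beta P_u(\chi_u\psi).
\]
Neither $\bar f$ nor $\pi_u(\bar f)$ depends on $\sigma_v$, so both are orthogonal to $g$. Therefore
\[
\ip g{D_u\bar f}=\frac\theta\beta\ip{P_ug}{\chi_u\psi}=\frac\theta\beta\E\big[\chi_u(g-D_ug)\psi\big].
\]
If $\chi_u=1$, then $n\ge1$, and the AM--GM inequality gives
\[
\frac\theta\beta\big|(g-D_ug)\psi\big|\le\frac{g^2}{2n}+(D_ug)^2+\frac{\theta^2}{4\beta^2}(2n+1)\psi^2 .
\]
Since $\sum_{u\sim v}\chi_u=n$, the first terms sum over $u$ to at most $g^2/2$. The second term is absorbed by $\|D_ug\|^2$ in~\eqref{eq:expand}. For the third, $te^{-t}\le1/e$ gives $2n+1\le2\beta^{-n}/(e\lambda\sqrt\beta)$.

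It remains to bound $\E[\chi_u\beta^{-n}\psi^2]$. Condition on the colors outside $\{u,v\}$. Let $\nu$ be the marginal of $\sigma_u$, and let $a_v(b)$ be the value of $a_v$ when $\sigma_u=b$. The conditional expectation equals
\[
\sum_b\nu(b)\frac{h_v(b)}{a_v(b)}\psi(b)^2
\le\sum_b\frac{\nu(b)}{a_v(b)}\psi(b)^2
=\min_{t\in\mathbb R}\sum_b\frac{\nu(b)}{a_v(b)}(\bar f(b)-t)^2
\le\frac{\Var_\nu\bar f}a .
\]
The equality holds because $\nu(b)/a_v(b)$ is proportional to $\pi_u(b)$. By Lemma~\ref{lem:edge}(b) and Minkowski's inequality, the average of $\Var_\nu\bar f$ is at most $(\|D_uf\|+\rho\|D_vf\|)^2/(1-\rho^2)^2$. Substituting into~\eqref{eq:expand} proves the lemma.
\end{proof}

For the second recursion, fix a vertex $v$ with degree $d$ and field $h$. Primes refer to the instance with $v$ deleted. Put
\[
p_c=\E'\beta^{n_v(c)},\qquad \bar a=\E'a_v=\sum_ch(c)p_c ,
\]
so that $\mu(\sigma_v=c)=h(c)p_c/\bar a$.

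Let $A$ be a random set containing each neighbor of $v$ independently with probability $\theta$. List $A$ as $u_1,u_2,\dots$ in a fixed order, and let $e_i$ be the number of neighbors of $u_i$ among $u_1,\dots,u_{i-1}$. If the neighborhood of $v$ spans $t$ edges, then $\E_A\sum_ie_i=\theta^2t$. Let $X_{A,c}$ indicate that no vertex of $A$ has color $c$. Then $\beta^{n_v(c)}=\E_AX_{A,c}$, the usual representation of a soft constraint as a random hard one.

\begin{lemma}\label{lem:cavity}
Let $y$ be a function of $\sigma_v$ with $\E y=0$ and $\|y\|=1$, and put $Y_A=\sum_cy(c)h(c)X_{A,c}$. For a function $F$, put $\bar F=P_vF$. Let $J_i$ be the largest value of $I_{u_i}(\bar F)$ among the instances obtained by deleting $v$ and feasibly pinning $u_1,\dots,u_{i-1}$. Then
\[
\ip Fy\le\ell_v(F)+\frac1{\bar a}\Big(\E_A\sum_iJ_i^2\Big)^{1/2}\Big(\E_A\Var'Y_A\Big)^{1/2}.
\]
Moreover, $\ell'_w(\bar F)\le\ell_w(F)$ if $w$ is not adjacent to $v$, and for $u\sim v$,
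\begin{equation}\label{eq:ell}
\ell'_u(\bar F)\le\frac{\ell_u(F)+\rho\,\ell_v(F)}{(1-\rho^2)\sqrt{1-\rho}} .
\end{equation}
\end{lemma}

\begin{proof}
We have $\ip Fy=\ip{D_vF}y+\ip{\bar F}y$, and the first term is at most $\ell_v(F)$. Put $Y=\E_AY_A$. Summing over the color of $v$ gives $\ip{\bar F}y=\E'[\bar FY]/\bar a$ and $\E'Y=\bar a\,\E y=0$. Hence
\[
\ip{\bar F}y=\frac1{\bar a}\E_A\Cov'(\bar F,Y_A).
\]
For fixed $A$, the function $Y_A$ depends only on $\sigma_A$. So its covariance with $\bar F$ is at most $\sd'(\E'[\bar F\mid\sigma_A])\,\sd'(Y_A)$. Reveal $\sigma_{u_1},\sigma_{u_2},\dots$ in order. The $i$th martingale increment of $\bar F$ has conditional variance at most $J_i^2$. The Cauchy--Schwarz inequality over $A$ now gives the first claim.

If $w$ is not adjacent to $v$, then $\sigma_w$ and $\sigma_v$ are independent given the other colors, and the bound on $\ell'_w$ follows from convexity of the variance. For $u\sim v$, the conditional law of $\sigma_u$ under $\mu'$ is $\pi_u$. This is at most $1/(1-\rho)$ times its marginal in the setting of Lemma~\ref{lem:edge}, so~\eqref{eq:ell} follows from part (b) of that lemma.
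\end{proof}

The next lemma bounds $p_c$ and $\bar a$ from below. For $t=0$ it is the familiar estimate on available colors in triangle-free graphs (compare~\cite{GMP05,GKM15}). Its point is the dependence on $t$.

\begin{lemma}\label{lem:sweep}
Put $L=q-\theta(\Delta-d)$. For every color $c$,
\[
p_c\ge(1-\rho)^d,\qquad\text{and}\qquad
\bar a\ge L\exp\left(-\frac a{a-1}\cdot\frac{\theta d+\theta^3t/a}L\right).
\]
\end{lemma}

\begin{proof}
Fix $A$. Draw $\sigma\sim\mu'$ and resample $u_1,u_2,\dots$ in order, each from its conditional law. The result has law $\mu'$, and it avoids $c$ on $A$ exactly when no update chooses $c$.

When $u_i$ is updated, $e_i$ of its neighbors have already been resampled, and the rest still have their colors in $\sigma$. Let $w_i(c)\le1$ be the weight of color $c$ at $u_i$, counting the field and only these remaining neighbors. Put $W_i=\sum_cw_i(c)$. Each of the $e_i$ resampled neighbors lowers the total weight by at most $\theta$. So, whatever the earlier updates did, $u_i$ chooses $c$ with probability at most
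\[
r_i(c)=\frac{w_i(c)}{\max\{a,\;W_i-\theta e_i\}} .
\]
These numbers depend only on $\sigma$ and $A$. They satisfy $r_i(c)\le1/a$ and $\sum_cr_i(c)\le1+\theta e_i/a$. It follows that
\[
p_c\ge\E_A\E_\sigma\prod_i(1-r_i(c))\ge\E_A(1-1/a)^{|A|}=(1-\rho)^d .
\]
For the second claim, use $1-r\ge\exp(-\frac a{a-1}r)$ for $r\le1/a$. Put $H=\sum_ch(c)$, and apply Jensen's inequality over $A$, $\sigma$ and a color drawn from $h/H$. Since $h\le1$,
\[
\bar a\ge H\exp\left(-\frac a{a-1}\cdot\frac{\E_A\sum_i(1+\theta e_i/a)}H\right).
\]
The expectation equals $\theta d+\theta^3t/a$. The right side increases with $H$, and $H\ge L$ by~\eqref{eq:a}.
\end{proof}

To bound $\Var'Y_A$, we show that different color classes have almost no positive correlation.

\begin{lemma}\label{lem:classes}
Suppose that $a\ge4$ and $\theta\Delta\le2a$. Consider an instance satisfying the Poincar\'e inequality with a constant $K\ge1$. For each color $c$, let $Y_c$ depend only on the set of vertices colored $c$. Then
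\[
\Var\Big(\sum_cY_c\Big)\le\big(1+O(K/\sqrt a)\big)\sum_c\Var Y_c ,
\]
where the implied constant is absolute.
\end{lemma}

\begin{proof}
Let $E_{v,c}$ be conditional expectation given $\sigma_{-v}$ and $\one[\sigma_v=c]$. Then $Q_{v,c}=E_{v,c}-P_v$ is an orthogonal projection onto a subspace of the range of $D_v$. Given $\sigma_{-v}$, let $p(c)$ be the probability that $\sigma_v=c$, and let $g(c)$ be the corresponding value of $D_vf$. The conditional second moment of $Q_{v,c}f$ is $\frac{p(c)}{1-p(c)}g(c)^2$. Hence
\begin{equation}\label{eq:Q}
D_v\preceq\sum_cQ_{v,c}\preceq\frac a{a-1}D_v .
\end{equation}
We claim that for every $f$, the functions $\xi_c=\sum_vQ_{v,c}f$ satisfy
\begin{equation}\label{eq:xi}
\sum_c\|\xi_c\|^2\le\frac a{a-1}\|\LL f\|^2+O(a^{-1/2})\,\EE(f).
\end{equation}
This implies the lemma. Indeed, let $Y=\sum_cY_c$ and solve $\LL f=Y-\E Y$. We have $D_vY_c=Q_{v,c}Y_c$ and $\E\xi_c=0$, so
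\[
\Var Y=\sum_c\ip{Y_c}{\LL f}=\sum_c\ip{Y_c}{\xi_c}\le\Big(\sum_c\Var Y_c\Big)^{1/2}\Big(\sum_c\|\xi_c\|^2\Big)^{1/2}.
\]
Now use~\eqref{eq:xi} together with $\EE(f)\le K\|\LL f\|^2$ and $\|\LL f\|^2=\Var Y$.

To prove~\eqref{eq:xi}, we compare $B_{uv}(f)=\sum_c\ip{Q_{u,c}f}{Q_{v,c}f}$ with $\ip{D_uf}{D_vf}$ for each ordered pair $(u,v)$. By~\eqref{eq:Q} and the Cauchy--Schwarz inequality, $B_{uv}(r)\le\frac a{a-1}\|r\|^2$ for every $r$. If $u$ and $v$ are equal or not adjacent, the operators $Q_{u,c},Q_{v,c},D_u,D_v$ commute. Then
\[
B_{uv}(f)=B_{uv}(D_uD_vf)\le\frac a{a-1}\ip{D_uf}{D_vf}.
\]
Now let $uv$ be an edge, and condition on all other colors. Put $T=\sum_cQ_{u,c}Q_{v,c}-D_uD_v$. We first show that
\begin{equation}\label{eq:T}
\|T\alpha\|=O(\theta a^{-3/2})\,\sd(\alpha)\qquad\text{for every function $\alpha$ of $\sigma_v$.}
\end{equation}
Since $D_u\alpha=0$,
\[
T\alpha=\sum_cQ_{u,c}E_{v,c}\alpha-\Big(\sum_cQ_{u,c}-D_u\Big)P_v\alpha .
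\]
The second term has norm at most $\rho\,\sd(\alpha)/(a-1)$, by~\eqref{eq:Q} and Lemma~\ref{lem:edge}(a). The first term equals $D_us$, where $s=s(\sigma_u,\sigma_v)$ is given by
\[
s(c,c')=(E_{v,c}\alpha)(c,c')-\E\big[E_{v,c}\alpha\mid\sigma_u\ne c,\ \sigma_v=c'\big]\quad(c'\ne c),\qquad s(c,c)=0 .
\]
Normalize $\alpha$ to have mean $0$ and variance $1$ under $\pi_v$, so that $\sd(\alpha)\ge\sqrt{1-\rho}$. Put $k=\pi_v\alpha$. Then $|k(b)|\le a^{-1/2}$ and $\sum_b|k(b)|\le1$. On the event $\sigma_v\ne c$, the value of $E_{v,c}\alpha$ is
\[
-\frac{k(c)}{1-\pi_v(c)}\quad\text{if }\sigma_u=c,\qquad\qquad
-\frac{k(c)+\theta k(b)}{1-\pi_v(c)-\theta\pi_v(b)}\quad\text{if }\sigma_u=b\ne c .
\]
The difference of these two values is $\theta k(b)+O(\theta a^{-3/2})$. The law of $\sigma_u$ given $\sigma_u\ne c$ and $\sigma_v=c'$ is within total variation distance $2/a$ of $\pi_u$. So, with the constant $\bar k=\sum_b\pi_u(b)k(b)$, we have pointwise
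\[
s=\theta\bar k\,\big(1-\one[\sigma_u=\sigma_v]\big)+O(\theta a^{-3/2}).
\]
Here $|\bar k|\le1/a$, the indicator has norm at most $a^{-1/2}$, and $D_u$ annihilates constants. This proves~\eqref{eq:T}. By symmetry, $T^*$ satisfies the same bound on functions of $\sigma_u$.

Write $f=f_u+f_v+r$ as in Lemma~\ref{lem:edge}(c). We have $Tf_u=0$, $T^*f_v=0$ and $T=D_uT$. Therefore
\begin{align*}
\ip f{Tf}&=\ip{D_uf}{Tf_v}+\ip{T^*f_u}r+\ip r{Tr}\\
&\le O(\theta a^{-3/2})\|D_uf\|\,\|D_vf\|+\frac{\|r\|^2}{a-1}.
\end{align*}
Bounding $\|r\|^2$ by the second inequality of Lemma~\ref{lem:edge}(c) gives
\[
B_{uv}(f)\le\frac a{a-1}\ip{D_uf}{D_vf}+O(\theta a^{-3/2})\big(\|D_uf\|^2+\|D_vf\|^2\big).
\]
Average over the conditioning and sum over all pairs. Since $\theta\Delta\le2a$, this gives~\eqref{eq:xi}.
\end{proof}

\section{Strong Spatial Mixing}

We deduce Theorem~\ref{thm:ssm} from the following estimate. For $\gamma<1$, write
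\[
M_v(F)=\max_w\gamma^{\dist(v,w)}\ell_w(F),
\]
where $\gamma^\infty=0$.

\begin{theorem}\label{thm:decay}
There is an absolute constant $q_0$ with the following property. Suppose that (i) holds, or that
\begin{enumerate}
\item[(ii$'$)] $q\ge q_0$ and $q\ge\frac{11}7\theta\Delta$.
\end{enumerate}
Then there are $C>0$ and $\gamma<1$ such that $I_v(F)\le C\,M_v(F)$ for every instance, vertex $v$ and function $F$. Under (ii$'$), $C$ and $\gamma$ are absolute constants.
\end{theorem}

Take $\Delta_0=6q_0$. If (ii) holds and $q<q_0$, then $\theta\le\frac18$ and $\beta^3>\frac7{11}$, so (i) holds. Hence Theorem~\ref{thm:decay} applies under either hypothesis of Theorem~\ref{thm:ssm}. In both of its cases we can choose $a\ge q/3$, as the proofs below show.

\begin{proof}[Proof of Theorem~\ref{thm:ssm}]
The pinnings $\tau$ and $\tau'$ give two instances on $G[V\setminus\Lambda]$, with fields $h^0$ and $h^1$. These differ only at neighbors of $S$. For $0<x<1$, the fields $h^x=(1-x)h^0+xh^1$ define an instance. For every function $\Phi$,
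\begin{equation}\label{eq:interp}
\frac{d}{dx}\E_x\Phi=\sum_u\Cov_x(\Phi,H_u),\qquad H_u=\frac{h^1_u(\sigma_u)-h^0_u(\sigma_u)}{h^x_u(\sigma_u)} .
\end{equation}
We have $|h^1_u-h^0_u|\le h_u^x/\min\{x,1-x\}$ and $|h^1_u-h^0_u|\le1$. Hence
\begin{equation}\label{eq:H}
\E_x[H_u^2\mid\sigma_{-u}]\le\frac q{a\min\{x,1-x\}}\le\omega(x)^2,\qquad
\omega(x)=\sqrt{\frac3{\min\{x,1-x\}}},
\end{equation}
and $\int_0^1\omega<5$. Let $\Phi$ be the indicator of an event about $\sigma_v$, and put $H=\sum_uH_u$. By Theorem~\ref{thm:decay}, the derivative in~\eqref{eq:interp} has absolute value at most $I_v(H)\le C\gamma^{\dist(v,S)-1}\omega(x)$. Since $\E_x\Phi$ is continuous on $[0,1]$, integration gives
$\|\mu_v^\tau-\mu_v^{\tau'}\|_{\mathrm{TV}}\le5C\gamma^{\dist(v,S)-1}$.
\end{proof}

\subsection{The case $\beta\ge3/4$}

\begin{proof}[Proof of Theorem~\ref{thm:decay} under (i)]
We first check that $\kappa<1$ in Lemma~\ref{lem:bochner}. Take $a=q\beta^{\Delta/q}=qe^{-z}$, where $z=\lambda\Delta/q$. Since $\theta\le\lambda\le\theta/\sqrt\beta$, condition (i) gives $z\le\beta^{5/2}$. In particular $a\ge q/e>1$, so $1-\rho\ge\beta$. Therefore
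\[
\kappa\le\frac\theta\lambda\cdot\frac{\theta\Delta}q\cdot\frac{e^{z-1}}{\beta^{9/2}}
\le\exp\Big(\tfrac32\lambda+e^{-5\lambda/2}-1\Big).
\]
The exponent is convex in $\lambda$, vanishes at $0$, and is negative at $0.4$. Since $0<\lambda\le\ln\frac43<0.4$, we get $\kappa<1$. Fix $\gamma$ with $\sqrt\kappa<\gamma<1$.

Let $o$ be a vertex, and solve $\LL f=F-\E F$. If $y$ is a centered function of $\sigma_o$, then $\ip Fy=\ip f{\LL y}=\ip{D_of}y$. So $I_o(F)\le\|D_of\|$.

Choose $v$ to maximize $\gamma^{\dist(o,v)}\|D_vf\|$. We may assume that the maximum is positive. Then $\|D_uf\|\le\|D_vf\|/\gamma$ for all $u\sim v$, and Lemma~\ref{lem:bochner} gives
\[
(1-\kappa/\gamma^2)\|D_vf\|^2\le2\ip{D_vf}F\le2\|D_vf\|\,\ell_v(F).
\]
It follows that
\[
I_o(F)\le\gamma^{\dist(o,v)}\|D_vf\|\le\frac2{1-\kappa/\gamma^2}\,M_o(F).\qedhere
\]
\end{proof}

\subsection{The general case, including colorings}

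Increasing $\Delta$ only enlarges the class of instances, so we may assume that $\theta\Delta=\frac7{11}q$. Take $a=q-\theta\Delta=\frac4{11}q$, and put
\[
\zeta=\rho\Delta=\theta\Delta/a=\tfrac74 .
\]
In this subsection, $o(1)$ tends to zero as $q\to\infty$, uniformly in $\beta$ and in the instance.

We first derive a Poincar\'e inequality from bounded influence. The argument follows Chen and Feng~\cite{CF24}, with the seminorm $\ell(F)=\max_w\ell_w(F)$ in place of the Lipschitz constant.

\begin{lemma}\label{lem:poincare}
For every $C_1\ge1$ there are $K$ and $q_1$ such that the following holds for all $q\ge q_1$ and all $n$. Suppose that $I_v(F)\le C_1\ell(F)$ for all $v$ and $F$ in all instances with at most $n$ vertices. Then these instances satisfy the Poincar\'e inequality with constant $K$.
\end{lemma}

\begin{proof}
Let $m_0=\lceil8C_1\rceil$ and $k=8m_0$. Partition the vertices into $U_1,\dots,U_k$ so that every vertex has at most $2\Delta/k$ neighbors in each part. For large $q$ this is possible by the Lov\'asz Local Lemma. Indeed, in a uniformly random partition, each bad event has probability at most $e^{-\Delta/(3k)}$ and depends on at most $k\Delta^2$ others.

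Suppose that all but $m\ge m_0$ parts have been pinned. Let $R$ be the average of the operators $\E[\,\cdot\mid\sigma_{U_j}]$ over the $m$ free parts. Put $\varphi=\E[F\mid\sigma_{U_j}]$, and note that $\ell_v(\varphi)=0$ for $v\notin U_j$.

For $v\in U_j$, pin $U_j\setminus\{v\}$ as well. By hypothesis, $\varphi$ has standard deviation at most $C_1\ell(F)$ under the marginal of $\sigma_v$ in this instance. If $h$ is the field of $v$ there, this marginal is at least $h(1-\rho)^\Delta/q$ by Lemma~\ref{lem:sweep}. The law of $\sigma_v$ given all other colors is at most $h/a$. The ratio of these two bounds is $\frac{11}4e^{7/4}+o(1)<16$. So $\ell_v(\varphi)\le4C_1\ell(F)$.

It follows that $\ell(RF)\le(4C_1/m)\,\ell(F)\le\frac12\ell(F)$. The seminorm $\ell$ vanishes only on constants, so the nontrivial eigenvalues of $R$ are at most $\frac12$. That is,
\[
\Var F\le\frac2m\sum_j\E\,\Var(F\mid\sigma_{U_j}).
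\]
Apply this repeatedly until $m_0$ parts remain free, losing a factor at most $2^k$. The remaining graph has maximum degree at most $\Delta/4$. On it, Lemma~\ref{lem:edge}(c) gives
\[
\|\LL f\|^2\ge\Big(1-\frac{\rho\Delta}{4\sqrt{1-\rho^2}}\Big)\EE(f)\ge\frac12\EE(f)
\]
for large $q$. The Dirichlet forms of the pinned instances average to at most $\EE(F)$, so we can take $K=2^{k+1}$.
\end{proof}

The constant $\frac{11}7$ comes from the following inequality.

\begin{lemma}\label{lem:calc}
For $0<z\le\zeta$,
\[
\frac{1-e^{-z}}{ez}\exp\Big(\frac{(1+\zeta)z}{1+z}\Big)\le\frac{e^\zeta-1}{e\zeta}<0.9995 .
\]
\end{lemma}

\begin{proof}
The first inequality is an equality at $z=\zeta$, so it suffices to show that the left side increases. Its logarithmic derivative is $\frac{11/4}{(1+z)^2}-\psi(z)$, where $\psi(z)=\frac1z-\frac1{e^z-1}$. Here $\psi(z)$ is the mean, and $-\psi'(z)$ the variance, of the density proportional to $e^{-zx}$ on $[0,1]$. So $-\frac14\le\psi'\le0$.

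From $e^{7/4}=5.75460\ldots$ we get the numerical bound in the statement, and also $0.36<\psi(\zeta)<\frac4{11}$. On $(0,\zeta]$ we therefore have $2\psi+(1+z)\psi'\ge0.72-\frac{11}{16}>0$. Hence $(1+z)^2\psi(z)$ increases there, and it is at most $(\frac{11}4)^2\psi(\zeta)<\frac{11}4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay} under (ii$'$)]
Fix $\eps=10^{-4}$, $\gamma^2=0.9999$ and $C_0=3/\eps$. We show, by induction on the number of vertices, that for all sufficiently large $q$,
\begin{equation}\label{eq:ind}
I_v(F)\le C_0\sqrt{\eps+d_v/\Delta}\;M_v(F).
\end{equation}
The lower bound required on $q$ will depend only on the constants just fixed.

If $d_v=0$, then $I_v(F)\le\ell_v(F)$ and~\eqref{eq:ind} holds. Otherwise, use the notation of Lemmas~\ref{lem:cavity} and~\ref{lem:sweep}, and put
\[
M=M_v(F),\qquad\delta=d/\Delta,\qquad z=\zeta\delta,\qquad m=\delta-\theta t/\Delta^2 .
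\]
Since $t\le d\Delta/2$, we have $0\le m\le\delta$. We estimate the three quantities in Lemma~\ref{lem:cavity}.

\smallskip\noindent\emph{The influences of the neighbors.}
In the instances defining $J_i$, the vertex $u_i$ has degree at most $\Delta-e_i$. Deleting and pinning vertices cannot decrease distances, and pinning cannot increase local variations. So the bounds on $\ell'$ in Lemma~\ref{lem:cavity} give $M_{u_i}(\bar F)\le(1+o(1))M/\gamma$ in these instances. By induction,
\begin{equation}\label{eq:J}
\E_A\sum_iJ_i^2\le(1+o(1))\frac{C_0^2M^2}{\gamma^2}\,\E_A\sum_i\Big(\eps+1-\frac{e_i}\Delta\Big)
=(1+o(1))\frac{C_0^2M^2}{\gamma^2}\,\theta\Delta\,(\eps\delta+m).
\end{equation}

\smallskip\noindent\emph{The variance.}
By induction and Lemma~\ref{lem:poincare} with $C_1=2C_0$, the measure $\mu'$ satisfies the Poincar\'e inequality with an absolute constant. So Lemma~\ref{lem:classes} applies to $Y_A$. By concavity, $\E_A\Var'X_{A,c}\le p_c(1-p_c)$. By Lemma~\ref{lem:sweep}, $1-p_c\le(1+o(1))(1-e^{-z})$. Also $h\le1$ and $\sum_cy(c)^2h(c)p_c=\bar a$. Therefore
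\begin{equation}\label{eq:V}
\E_A\Var'Y_A\le(1+o(1))\sum_cy(c)^2h(c)^2p_c(1-p_c)\le(1+o(1))\,\bar a\,(1-e^{-z}).
\end{equation}

\smallskip\noindent\emph{The normalization.}
In Lemma~\ref{lem:sweep} we have $L=a(1+z)$, $\theta d=az$ and $\theta^3t/a=a\zeta^2(\delta-m)$. Hence
\[
\bar a\ge(1-o(1))\,a(1+z)\exp\Big(-\frac{(1+\zeta)z-\zeta^2m}{1+z}\Big).
\]
Apply $xe^{-x}\le1/e$ with $x=\zeta^2m/(1+z)$. This removes the dependence on the number of triangles:
\[
\frac{\theta\Delta m}{\bar a}\le\frac{1+o(1)}{e\zeta}\exp\Big(\frac{(1+\zeta)z}{1+z}\Big).
\]
Since $1/\zeta=\delta/z$, Lemma~\ref{lem:calc} and the bound $\theta\Delta/\bar a\le\zeta<2$ give
\begin{equation}\label{eq:N}
\frac{\theta\Delta(\eps\delta+m)(1-e^{-z})}{\bar a}\le(1+o(1))(0.9995+2\eps)\,\delta .
\end{equation}

\smallskip
We have $0.9995+2\eps<\gamma^2$. So for large $q$, Lemma~\ref{lem:cavity} and \eqref{eq:J}--\eqref{eq:N} give $\ip Fy\le(1+C_0\sqrt\delta)M$ for every $y$ as in that lemma. Finally,
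\[
C_0\big(\sqrt{\eps+\delta}-\sqrt\delta\big)\ge\frac{C_0\eps}{2\sqrt{1+\eps}}\ge1 .
\]
This proves~\eqref{eq:ind}, and the theorem follows with $C=2C_0$.
\end{proof}

\section{Approximate Counting and Sampling}

The model has \emph{coupling independence} with constant $B$ if, whenever two pinnings $\tau,\tau'$ differ at one vertex, $\mu^\tau$ and $\mu^{\tau'}$ have a coupling with expected Hamming distance at most $B$.

\begin{lemma}\label{lem:ci}
Under (i) or (ii), the model has coupling independence with constant $5C\Delta$ on graphs of maximum degree at most $\Delta$, where $C$ is the constant of Theorem~\ref{thm:decay}.
\end{lemma}

\begin{proof}
Let $\Phi$ be $1$-Lipschitz for the Hamming distance. Then $\ell(\Phi)\le1$, so $I_u(\Phi)\le C$ for every $u$. At most $\Delta$ terms in~\eqref{eq:interp} are nonzero. By~\eqref{eq:H}, each has absolute value at most $I_u(\Phi)\,\sd(H_u)\le C\omega(x)$. Hence $|\E_1\Phi-\E_0\Phi|\le5C\Delta$, and Kantorovich duality gives the coupling.
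\end{proof}

We use the following theorem of Chen, Feng, Guo, Zhang and Zou. A spin system is \emph{permissive} if $\mu^\tau$ is well defined for every pinning $\tau$.

\begin{theorem}[\cite{CFGZZ24}]\label{thm:cfgzz}
Fix $q$, $\Delta\ge3$ and $b,B>0$. There is an FPTAS for the partition function of permissive $q$-spin systems on graphs of maximum degree at most $\Delta$ that have coupling independence with constant $B$, and in which every nonzero marginal probability $\mu_v^\tau(c)$ is at least $b$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:fptas}]
The model is permissive, because $\beta>0$ or $q\ge\Delta+2$. A nonzero marginal is at least $\beta^\Delta/q$ if $\beta>0$. If $\beta=0$, it is at least $(1-\rho)^\Delta/q$ by Lemma~\ref{lem:sweep}. Now apply Lemma~\ref{lem:ci} and Theorem~\ref{thm:cfgzz}.
\end{proof}

The proofs also give a sampler and a zero-free region.

\begin{corollary}
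Under (i) or (ii), the Glauber dynamics on an $n$-vertex graph of maximum degree at most $\Delta$ has spectral gap $\Omega(1/n)$. If $\Delta\ge\Delta_0$ and $q\ge\frac{11}7\Delta$, the partition functions of all such graphs are nonzero for $\beta$ in a common complex neighborhood of $[0,1]$.
\end{corollary}

\begin{proof}
Under (i), sum Lemma~\ref{lem:bochner} over $v$ and use convexity of the square. This gives $2\|\LL f\|^2\ge(1-\kappa)\EE(f)$. Under (ii$'$), apply Lemma~\ref{lem:poincare}.

For the second claim we use the transfer theorem of Shao and Shi~\cite{SS26}. For $q\ge\Delta+1$ and a class of graphs of maximum degree at most $\Delta$ closed under induced subgraphs, it derives such a neighborhood from coupling independence with one constant for all $\beta\in[0,1]$. Condition (ii$'$) holds for every $\beta<1$, so Lemma~\ref{lem:ci} gives one constant for all of them. The case $\beta=1$ is trivial.
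\end{proof}

\end{document}
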